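\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Kc}{\mathcal{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mat}{Mat}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}

\begin{document}

\title{The Existence of Complete Curves is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A divisor on a projective variety meets every curve exactly when its complement contains no complete curve. The classical sufficient condition for this, ampleness, is decidable on smooth varieties. We show that the property itself is not. Whether a quasi-projective variety contains a complete curve is a $\Sigma_1^0$-complete problem, already for smooth rational varieties of dimension~24 defined over~$\QQ$. Moreover, every recursively enumerable set of positive integers is the set of those fibres of some smooth family which contain a complete curve. We also prove undecidability for the existence of finite multisections over the projective line, and show that Hochster's superheight of an ideal is not computable.
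\end{abstract}

\section{Introduction}

\subsection{Complete Curves and Decision Problems}

An affine variety contains no complete curve, while a projective variety of positive dimension is covered by them. For the varieties in between, the existence of a complete curve is one of the first things one would like to know. For moduli spaces, it asks whether there is a complete non-constant family of the objects being classified, see for instance~\cite{Diaz}. For the complement of an effective divisor $D$ in a projective variety, it asks whether some curve misses~$D$. This is the simplest obstruction to $D$ being the support of an ample divisor~\cite{Hartshorne}.

The set of complete curves need not be a bounded family. Answering a question of Totaro~\cite{Totaro}, Lesieutre and Ottem~\cite{LO} proved the following.

\begin{theorem}[J.~Lesieutre, J.\,C.~Ottem, 2016]
There is a complex quasi-projective variety whose complete subvarieties of positive dimension form a countably infinite set.
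\end{theorem}

We study the algorithmic side of the question. Poonen~\cite{Sampler} surveys decision problems in algebraic geometry. Yasuda~\cite{Yasuda} considers those concerning positivity of divisors. He shows that very ampleness is decidable, and that so is ampleness on smooth varieties; he leaves nefness, bigness and pseudo-effectivity open.

On the negative side, Denef~\cite{Denef} proved that Hilbert's tenth problem is unsolvable over polynomial rings of characteristic zero. Kanel-Belov and Chilikov~\cite{KBC} showed that the existence of an embedding of one variety into another is undecidable, see also Koll\'ar~\cite{Kollar}. Further undecidable problems concern automorphisms~\cite{PoonenAut} and orbits of subvarieties~\cite{Bell}.

The results on polynomial solutions and embeddings are the closest to ours, but in them the source of the map is prescribed. If an arbitrary curve is allowed as a source, then one may pass to finite covers. This amounts to solving equations in an algebraic closure, which can restore decidability. Thus Rumely~\cite{Rumely} proved that Hilbert's tenth problem over the ring of all algebraic integers is solvable. The local-global principle behind his theorem requires at least one place to be left unconstrained~\cite{MB}. A complete curve, in contrast, is subject to a constraint at each of its points.

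To our knowledge, the decidability of the existence of a complete curve has not been determined before. We show that there is no algorithm for it. More precisely, we prove:
\begin{enumerate}
\item undecidability and $\Sigma_1^0$-completeness, for smooth rational varieties of any fixed dimension $n\ge 24$;
\item that the fibres containing a complete curve, in a smooth one-parameter family, can form any recursively enumerable (r.e.) set of positive integers;
\item undecidability of the corresponding problems for divisors, for subvarieties of higher dimension, and for multisections;
\item undecidability of every property lying between the Hartogs extension property and the absence of complete curves, and non-computability of superheight.
\end{enumerate}

\subsection{Inputs and Conventions}

We fix an algebraically closed field $K$ of characteristic zero. An input consists of two finite lists of homogeneous polynomials over $\QQ$, which define closed subsets $Z\subseteq X\subseteq\PP^N$. It represents $U=X\setminus Z$. Geometric terms, including points and curves, refer to the base change to~$K$.

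\begin{df}
A \emph{complete curve} in $U$ is an irreducible closed subvariety of dimension one which is projective.
\end{df}

A morphism from a complete curve to an affine variety is constant, and a non-constant morphism from it to $\PP^1$ is finite and surjective. Blow-ups, fibre products and closures of explicitly given varieties can be computed by elimination. We use these facts without further mention.

Our source of undecidability is the theorem of Davis, Putnam, Robinson and Matiyasevich~\cite{Mat}, with the bound on the number of unknowns due to Sun~\cite{Sun}.

\begin{theorem}[Yu.~Matiyasevich, 1970; Z.-W.~Sun, 2021]\label{Th:DPRM}
For every r.e.\ set $A\subseteq\NN$ there is a polynomial $g\in\ZZ[a,z_1,\ldots,z_{11}]$ such that, for $a\in\NN$,
$$a\in A \iff g(a,z_1,\ldots,z_{11})=0 \mbox{ for some } z_1,\ldots,z_{11}\in\ZZ.$$
\end{theorem}

The value 11 affects only our dimension bound: $k$ unknowns give dimension $2k+2$. A recent result of Sun and Xie, reported in~\cite{Sun26}, allows $k=5$ and would lower 24 to~12. We do not rely on it.

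\subsection{Some Intuition: Curves as Tests}

We use two families of surfaces. The first has a parameter $t\ne0$ and contains a complete curve exactly when $t$ is an integer. The second has a parameter $s$ and contains a complete curve exactly when $s=0$. So the first family tests integrality, and the second tests an equation.

Neither family is new. The first consists of Okamoto's spaces of initial conditions for the sixth Painlev\'e equation~\cite{Okamoto,Sakai}, taken along one line in their parameter space. Complete curves in these spaces correspond to Riccati solutions and were classified by Saito and Terajima~\cite{ST}. Accordingly, Lemmas~\ref{Lm:nec} and~\ref{Lm:suf} below are known in substance. We prove them directly, since we need the exact set of parameters. The second family is the standard simultaneous resolution of the deformation of a quadric cone.

The remaining task is to run several tests together. A direct product will not do: it contains a complete curve as soon as \emph{one} of its factors does. However, all our surfaces map to $\PP^1$ with affine fibres. A complete curve in their fibre product over $\PP^1$ has to move along the base, and therefore it moves in \emph{every} factor. Conversely, complete curves in the factors can always be matched after a finite cover. Thus the freedom to take covers is what makes the conjunction of tests possible.

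\section{Undecidability}

\begin{theorem}\label{Th:undec}
There is no algorithm which decides whether a given smooth quasi-projective variety over $\QQ$ contains a complete curve. This remains true for rational varieties of dimension~24.
\end{theorem}

\subsection{Encoding I: Integers}\label{Ss:int}

For $i=1,\ldots,4$ put $a_i=i$ and $c_i=\prod_{j\ne i}(a_i-a_j)$. By Lagrange interpolation, $\sum_i h(a_i)/c_i$ is the coefficient of $x^3$ in any polynomial $h(x)$ of degree at most~3. Hence
\begin{equation}\label{Eq:Lagrange}
\sum_{i=1}^4\frac{h(a_i)}{c_i}=0\qquad\mbox{if }\deg h\le2 .
\end{equation}

Let $F$ be the Hirzebruch surface obtained from the total space of $\Oc_{\PP^1}(2)$ by adding the section $\Sigma$ at infinity. Over $x\ne\infty$ we use the fibre coordinate~$y$. Let $\Phi$ be the class of a fibre and $H=\Sigma+2\Phi$. Then
$$\Sigma^2=-2,\quad H^2=2,\quad H\cdot\Sigma=0,\quad H\cdot\Phi=1,\quad -K_F=2H .$$
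The sections of $dH$, for $d\ge1$, are the polynomials
\begin{equation}\label{Eq:G}
G=g_0y^d+g_1(x)y^{d-1}+\dots+g_d(x),\qquad \deg g_j\le 2j .
\end{equation}
They form a space of dimension $(d+1)^2$. The zero set of $G$ misses $\Sigma$ if and only if $g_0\ne0$.

For $t\in K\setminus\{0\}$, let $S_t$ be the blow-up of $F$ at the eight distinct points
$$p_i^\pm=\bigl(a_i,\;c_i(1\pm t)\bigr),\qquad i=1,\ldots,4 .$$
Let $E_i^\pm$ be the exceptional curves, and let $\Phi_i$ be the strict transform of the fibre $x=a_i$. Its class is $\Phi-E_i^+-E_i^-$. Put
$$D=2\Sigma+\Phi_1+\Phi_2+\Phi_3+\Phi_4,\qquad V_t=S_t\setminus D .$$
The class of $D$ is $2H-\sum_i(E_i^++E_i^-)=-K_{S_t}$. We have $D\cdot\Sigma=-4+4=0$ and $D\cdot\Phi_i=2-2=0$. In particular, $D$ is nef.

The same construction with $t$ as a variable gives families $\Vc\subset\Sc$ over $\Gm$, defined over $\QQ$, with $\Sc$ projective over~$\Gm$. Away from $x=a_1,\ldots,a_4$, the family $\Vc$ is the product of $\Gm$ with the total space of $\Oc(2)$. Near $x=a_i$ it is covered by two charts with coordinates $(t,x,z)$, where
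\begin{equation}\label{Eq:chart}
y=c_i(1\pm t)+(x-a_i)z .
\end{equation}
Therefore $\Vc\to\Gm\times\PP^1$ is smooth, and each of its fibres is an affine line or a disjoint union of two affine lines.

We shall work with classes of the form
$$\alpha=dH-\sum_i\bigl(m_i^+E_i^++m_i^-E_i^-\bigr),\qquad d\ge1,\quad m_i^\pm\ge0,\quad m_i^++m_i^-=d .$$
Such a class is orthogonal to $\Sigma$ and to each $\Phi_i$. Write $e_i=m_i^+-m_i^-$. Since $(m_i^+)^2+(m_i^-)^2=(d^2+e_i^2)/2$, we have
\begin{equation}\label{Eq:square}
\alpha^2=-\frac12\sum_i e_i^2 .
\end{equation}
We also attach to $\alpha$ the monic polynomials
\begin{equation}\label{Eq:P}
\begin{aligned}
P_i(y)&=\bigl(y-c_i(1+t)\bigr)^{m_i^+}\bigl(y-c_i(1-t)\bigr)^{m_i^-}\\
&=y^d-c_i(d+e_it)\,y^{d-1}+\cdots .
\end{aligned}
\end{equation}

\begin{lemma}\label{Lm:nec}
If $V_t$ contains a complete curve, then $t\in\ZZ$.
\end{lemma}

\begin{proof}
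Let $C$ be such a curve. It is not one of the $E_i^\pm$, because these meet~$D$. Its image in $F$ is an irreducible curve which misses $\Sigma$. So the image has class $dH$ for some $d\ge1$, and has an equation~\eqref{Eq:G} with $g_0=1$. Let $m_i^\pm$ be its multiplicity at $p_i^\pm$. From $C\cdot\Phi_i=0$ we get $m_i^++m_i^-=d$, so the class of $C$ has the form above.

Since $K_{S_t}\cdot C=-D\cdot C=0$, the adjunction formula gives $C^2=2p_a(C)-2\ge-2$. By~\eqref{Eq:square}, $\sum e_i^2\le4$. Put $e=\sum e_i$. Then $|e|\le\sum e_i^2\le 4$. Also $e$ is even, because each $e_i$ has the parity of~$d$. Thus $e\in\{0,\pm2,\pm4\}$.

The polynomial $G(a_i,y)$ is monic of degree $d$ and vanishes to order at least $m_i^\pm$ at $c_i(1\pm t)$. Hence it equals $P_i$, and~\eqref{Eq:P} gives $g_1(a_i)=-c_i(d+e_it)$. Applying~\eqref{Eq:Lagrange} to $g_1$, we obtain
$$4d+et=0 .$$
As $d\ge1$, we have $e\ne0$. Then $e$ divides 4, and $t=-4d/e$ is an integer.
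\end{proof}

\begin{lemma}\label{Lm:suf}
If $t\in\ZZ\setminus\{0\}$, then $V_t$ contains a complete curve.
\end{lemma}

\begin{proof}
Let $\sigma=-t/|t|$. Choose $d$ and $(e_1,\ldots,e_4)$ as follows:
$$
\begin{array}{lll}
d=|t|, & (e_i)=\sigma\,(1,1,1,1), & \mbox{if $t$ is odd;}\\
d=|t|/2, & (e_i)=\sigma\,(1,1,1,-1), & \mbox{if $t\equiv2\pmod 4$;}\\
d=|t|/2, & (e_i)=\sigma\,(2,0,0,0), & \mbox{if $t\equiv0\pmod 4$.}
\end{array}
$$
In each case the numbers $m_i^\pm=(d\pm e_i)/2$ are non-negative integers, and
$$\sum_i e_i^2=4,\qquad \sum_i(d+e_it)=0 .$$
Let $\alpha$ be the corresponding class. By~\eqref{Eq:square}, $\alpha^2=-2$.

We claim that $\alpha$ is effective. We need a non-zero polynomial~\eqref{Eq:G} such that $\partial_x^u\partial_y^vG(p_i^\pm)=0$ whenever $u+v<m_i^\pm$. The number of these linear conditions is
$$\sum_{i,\pm}\frac{m_i^\pm(m_i^\pm+1)}{2}=\frac{(2d^2+2)+4d}{2}=(d+1)^2 .$$
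This equals the number of unknowns, so it suffices to save one condition.

For a fixed $i$, there are $m_i^++m_i^-=d$ conditions with $u=0$. Together they say that $P_i$ divides $G(a_i,y)$, that is, $G(a_i,y)=g_0P_i(y)$. Replace them by the $d$ equations obtained by comparing the coefficients of $y^{d-1},\ldots,y^0$ in this identity. The equation for $y^{d-1}$ reads
$$\frac{g_1(a_i)}{c_i}+g_0(d+e_it)=0 .$$
By~\eqref{Eq:Lagrange} and the choice of $d$ and $e_i$, the left-hand sides of these four equations add up to zero identically. So one equation is redundant, which proves the claim.

Take an effective divisor of class $\alpha$ and write it as $A'+A''$, where $A'$ is supported on $D$ and $A''$ has no component in common with~$D$. Both $\alpha$ and $D$ are orthogonal to every component of $D$. If $A''=0$, then $\alpha^2=\alpha\cdot A'=0$, which is false. So $A''\ne0$. Moreover,
$$D\cdot A''=D\cdot\alpha-D\cdot A'=0 .$$
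Hence $A''$ is disjoint from $D$, and each of its components is a complete curve in~$V_t$.
\end{proof}

\subsection{Encoding II: Equations}\label{Ss:eq}

View the points of $\PP^1$ as lines $\ell\subset K^2$, and let
$$\Qc=\{(s,\ell,M)\in\Aff^1\times\PP^1\times\Mat_2 \mid \im M\subseteq\ell,\ \tr M=s\} .$$
If $v$ spans $\ell$, then $M=vw^{\top}$ for a unique vector $w$, and the trace condition becomes $w^{\top}v=s$. So $\Qc\to\Aff^1\times\PP^1$ is a bundle of affine lines, trivial over each of the two standard charts of~$\PP^1$. Let $Q_s$ be the surface over $s\in K$.

\begin{lemma}\label{Lm:Q}
The surface $Q_s$ contains a complete curve if and only if $s=0$.
\end{lemma}

\begin{proof}
The surface $Q_0$ contains the curve $M=0$, which is a copy of $\PP^1$. If $s\ne0$, then $M\ne0$ and $\ell=\im M$ at every point of $Q_s$. In this case the projection of $Q_s$ to the affine space $\Mat_2$ is injective, so there is no complete curve.
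\end{proof}

\subsection{Undecidability via Fibre Products}

Let $f\in\ZZ[t_1,\ldots,t_k]$ and $B=\Gm^k\times\PP^1$. Pull back $\Qc$ to $B$ along $(t,x)\mapsto(f(t),x)$. For each $j=1,\ldots,k$, pull back $\Vc$ to $B$ along $(t,x)\mapsto(t_j,x)$. Define $U_f$ as the fibre product of these $k+1$ schemes over~$B$. Its fibre over $t\in\Gm^k$ is
$$U_{f,t}=Q_{f(t)}\times_{\PP^1}V_{t_1}\times_{\PP^1}\dots\times_{\PP^1}V_{t_k} .$$
This is a quasi-projective scheme over $\QQ$, and it can be computed from~$f$.

\begin{lemma}\label{Lm:smooth}
The scheme $U_f$ is a smooth irreducible rational variety of dimension $2k+2$. Every fibre of $U_f\to B$ is a disjoint union of affine spaces.
\end{lemma}

\begin{proof}
Each factor is smooth over $B$, with fibres which are disjoint unions of affine lines. This gives the last statement, and shows that $U_f\to B$ is smooth of relative dimension $k+1$. Over the dense open set $B^\circ$ given by $x\notin\{a_1,\ldots,a_4,\infty\}$, the scheme $U_f$ is $B^\circ\times\Aff^{k+1}$. A smooth morphism is open, so this irreducible rational open subset is dense in~$U_f$.
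\end{proof}

\begin{lemma}\label{Lm:key}
Every complete curve in $U_f$ lies in a fibre $U_{f,t}$ and maps onto $\PP^1$. The fibre $U_{f,t}$ contains a complete curve if and only if $t\in(\ZZ\setminus\{0\})^k$ and $f(t)=0$.
\end{lemma}

\begin{proof}
Let $C\subset U_f$ be a complete curve. Since $\Gm^k$ is affine, $C$ lies in some $U_{f,t}$. The map $C\to\PP^1$ is not constant, for otherwise $C$ would lie in a fibre of $U_f\to B$, contrary to Lemma~\ref{Lm:smooth}. This map factors through each of the surfaces $Q_{f(t)},V_{t_1},\ldots,V_{t_k}$. So the image of $C$ in each of them is a complete curve. Lemma~\ref{Lm:Q} gives $f(t)=0$, and Lemma~\ref{Lm:nec} gives $t_j\in\ZZ$ for all~$j$.

Conversely, let $t\in(\ZZ\setminus\{0\})^k$ and $f(t)=0$. By Lemmas~\ref{Lm:Q} and~\ref{Lm:suf}, there are complete curves $C_0\subset Q_0$ and $C_j\subset V_{t_j}$. The fibres of these surfaces over $\PP^1$ are affine, so all these curves are finite and surjective over $\PP^1$. Then the closed subscheme
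$$C_0\times_{\PP^1}C_1\times_{\PP^1}\dots\times_{\PP^1}C_k\subset U_{f,t}$$
is also finite and surjective over $\PP^1$. Any of its irreducible components which dominates $\PP^1$ is a complete curve.
\end{proof}

It remains to allow zero as a value of an unknown. For $g\in\ZZ[z_1,\ldots,z_k]$ and $I\subseteq\{1,\ldots,k\}$, let $g_I$ be obtained from $g$ by substituting $0$ for each $z_i$ with $i\in I$. Put
$$g^{\circ}=\prod_{I}g_I .$$
A zero of $g^\circ$ in $\ZZ^k$ yields a zero of $g$. Conversely, from a zero of $g$ we obtain a zero of $g^\circ$ in $(\ZZ\setminus\{0\})^k$, by changing its vanishing coordinates to~1. By Lemma~\ref{Lm:key},
\begin{equation}\label{Eq:red}
g\mbox{ has a zero in }\ZZ^k\iff U_{g^\circ}\mbox{ contains a complete curve.}
\end{equation}
Now apply Theorem~\ref{Th:DPRM} to an undecidable r.e.\ set. For $k=11$ the varieties in~\eqref{Eq:red} are smooth, rational and of dimension 24. This proves Theorem~\ref{Th:undec}.

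\section{$\Sigma_1^0$-completeness}

The reduction above is many-one, so it gives the exact complexity of the problem.

\begin{theorem}\label{Th:Sigma}
The set of inputs which contain a complete curve is $\Sigma_1^0$-complete. For each $n\ge24$, hardness is witnessed by smooth rational varieties of dimension~$n$.
\end{theorem}

\begin{proof}
Hardness for $n=24$ follows from~\eqref{Eq:red} and Theorem~\ref{Th:DPRM}. For larger $n$, take the product with $\Aff^{n-24}$, which does not affect the existence of a complete curve.

For the upper bound, let $U=X\setminus Z$. The one-dimensional effective cycles of a given degree which lie in $X$ and miss $Z$ form a constructible subset of a Chow variety, defined over $\QQ$. If this subset has a $K$-point, then it has a $\overline\QQ$-point. Taking the union of Galois conjugates, we see that $U$ contains a complete curve if and only if there is a one-dimensional closed set $Y\subseteq X$, defined over $\QQ$, with $Y\cap Z=\varnothing$. We can enumerate equations for $Y$ and check these conditions by Gr\"obner bases.
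\end{proof}

For a given degree, the non-emptiness of the constructible set in this proof is decidable. This has the following consequence.

\begin{cor}
No computable function of the input bounds the least degree of a complete curve in $U$, for all $U$ which contain one.
\end{cor}

Next, we show that the whole range of r.e.\ behaviour occurs in one-parameter families.

\begin{theorem}\label{Th:universal}
For every r.e.\ set $A$ of positive integers there are a smooth rational variety $U$ and a smooth morphism $\pi\colon U\to\Gm$, defined over $\QQ$, such that for all $c\in K\setminus\{0\}$
$$\pi^{-1}(c)\mbox{ contains a complete curve}\iff c\in A .$$
\end{theorem}

\begin{proof}
Take $g(a,z)$ as in Theorem~\ref{Th:DPRM}, and put
$$h(a,z,w)=g(a,z)^2+(a-w_1^2-w_2^2-w_3^2-w_4^2)^2 .$$
By the four squares theorem, an integer $a$ belongs to $A$ if and only if $h(a,z,w)=0$ for some integers $z,w$. Let $f$ be obtained by applying the operation $h\mapsto h^\circ$ to the unknowns $z,w$ only. Take $U=U_f$, and let $\pi$ be the coordinate on $\Gm^{16}$ corresponding to~$a$. The statement follows from Lemmas~\ref{Lm:smooth} and~\ref{Lm:key}.
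\end{proof}

For example, there is a family whose fibre over $c$ contains a complete curve exactly when $c$ is a prime number.

\section{Divisors, Subvarieties and Multisections}

We now transfer the result to three other forms of the problem. The first involves projective varieties only.

\begin{theorem}\label{Th:divisor}
Given a smooth projective rational variety $X$ of dimension 24 over $\QQ$ and a simple normal crossing divisor $\Delta$ on it, it is undecidable whether $\Delta$ meets every curve in~$X$.
\end{theorem}

\begin{proof}
Apply constructive resolution of singularities and principalization~\cite{BM} to a projective closure of $U_f$ and to the ideal of its boundary. This computes a smooth projective $X\supset U_f$ for which $\Delta=X\setminus U_f$ is a simple normal crossing divisor. It meets every curve if and only if $U_f$ contains no complete curve.
\end{proof}

\begin{theorem}
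For each fixed $r\ge1$, it is undecidable whether a smooth rational quasi-projective variety contains a complete subvariety of dimension~$r$. This remains so under the promise that it contains either such a subvariety or no complete curve at all.
\end{theorem}

\begin{proof}
Consider $U_f^{\,r}$. If $C\subset U_f$ is a complete curve, then $C^r$ is a complete subvariety of dimension $r$. If $U_f$ has no complete curve, then every projection of a complete subvariety of $U_f^{\,r}$ is a point.
\end{proof}

A \emph{finite multisection} of a morphism $U\to\PP^1$ is an irreducible closed curve in $U$ which is finite over~$\PP^1$. For an affine morphism, this is a solution in algebraic functions of a system of polynomial equations, required to be integral at every place. The next theorem shows how much depends on the last place.

\begin{theorem}
It is undecidable whether a smooth affine morphism $U\to\PP^1$ has a finite multisection. This remains so for morphisms which have a section over $\PP^1\setminus\{b\}$ for every point~$b$.
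\end{theorem}

\begin{proof}
Consider $U_f\to\PP^1$. By Lemma~\ref{Lm:key}, its finite multisections are exactly the complete curves in $U_f$.

The divisor $3\Sigma+\sum_i\Phi_i$ has degree 3 on an irreducible fibre of $S_t\to\PP^1$, and degree 1 on each $\Phi_i$ and each $E_i^\pm$. So it is relatively ample on $\Sc\to\Gm\times\PP^1$, and its complement $\Vc$ is affine over $\Gm\times\PP^1$. The bundle $\Qc$ is affine over its base as well. Hence $U_f\to B\to\PP^1$ is affine. It is smooth by the proof of Lemma~\ref{Lm:smooth}.

Fix any $t\in\Gm^k$. By~\eqref{Eq:chart}, removing the curves $E_i^-$ from $V_{t_j}$ leaves a bundle of affine lines over $\PP^1$, that is, a torsor under a line bundle. The surface $Q_{f(t)}$ is such a torsor too. These torsors have sections over the affine curve $\PP^1\setminus\{b\}$, and together the sections give a section of $U_{f,t}$.
\end{proof}

\section{The Hartogs Property and Superheight}

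When $f$ has no zero in $(\ZZ\setminus\{0\})^k$, the variety $U_f$ satisfies more than the absence of complete curves.

\begin{df}
A variety $U$ has the \emph{Hartogs property} if, for every normal surface $T$ and every point $P\in T$, each morphism $T\setminus\{P\}\to U$ extends to a morphism $T\to U$.
\end{df}

Affine varieties have this property. A variety with a complete curve does not have it, as one sees from the projection of a punctured normal cone onto that curve.

\begin{theorem}\label{Th:between}
Let $\Kc$ be a class of smooth quasi-projective varieties which includes all those with the Hartogs property, and none of those with a complete curve. Then membership in $\Kc$ is $\Pi_1^0$-hard, and hence undecidable.
\end{theorem}

We first compactify $U_f$ over $\Gm^k$. Let
$$\overline\Qc=\{(s,\ell,[M:z])\in\Aff^1\times\PP^1\times\PP^4\mid \im M\subseteq\ell,\ \tr M=sz\} .$$
Then $\Qc$ is the complement of the divisor $z=0$. This divisor is pulled back from a hyperplane, so it is nef on the fibres over~$\Aff^1$.

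Repeat the definition of $U_f$ with $\overline\Qc$ and $\Sc$ in place of $\Qc$ and $\Vc$, and let $X_f$ be the closure of $U_f$ in the result. It is projective over $\Gm^k$. Let $\Delta_f$ be the sum of the pull-backs to $X_f$ of the divisor $z=0$ and of the $k$ copies of~$D$. This is an effective Cartier divisor with support $X_f\setminus U_f$. Since $D$ is nef on each $S_t$, the divisor $\Delta_f$ is nef on every fibre over $\Gm^k$.

\begin{lemma}\label{Lm:Hartogs}
If $U_f$ contains no complete curve, then it has the Hartogs property.
\end{lemma}

\begin{proof}
Let $\varphi\colon T\setminus\{P\}\to U_f$ be a morphism. The question is local at $P$, so we may assume that $T\setminus\{P\}$ is smooth. By normality, the composite map to $\Gm^k$ extends to a morphism $\tau\colon T\to\Gm^k$. Resolve the closure of the graph of $\varphi$ in $T\times_{\Gm^k}X_f$. We obtain a smooth surface $T'$, a projective birational morphism $\rho\colon T'\to T$ which is an isomorphism outside $P$, and a morphism $\psi\colon T'\to X_f$ extending $\varphi$.

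The set $E=\rho^{-1}(P)$ is complete and connected. The effective divisor $\Gamma=\psi^*\Delta_f$ is supported on $E$. Every curve in $E$ maps into the fibre over $\tau(P)$, so $\Gamma$ has non-negative degree on it. Hence $\Gamma^2\ge0$. The intersection form on the curves in $E$ is negative definite~\cite{Mumford}, so $\Gamma=0$.

Thus $\psi(E)\subset U_f$, and by assumption $\psi(E)$ is a point. The preimage of an affine neighbourhood of this point contains the preimage under $\rho$ of a neighbourhood of~$P$. Since $\rho_*\Oc_{T'}=\Oc_T$, the morphism $\psi$ descends to $T$.
\end{proof}

By Lemma~\ref{Lm:Hartogs} and~\eqref{Eq:red}, we have $U_{g^\circ}\in\Kc$ if and only if $g$ has no integer zero. This proves Theorem~\ref{Th:between}.

We finish with an application to commutative algebra. The \emph{superheight} of an ideal $I\subset R$, introduced by Hochster~\cite{Hochster}, is the supremum of the heights of the proper ideals $IR'$, over all Noetherian $R$-algebras~$R'$. We need two facts, taken from Brenner~\cite[Theorems 5.1 and 3.4]{Brenner}. The first rests on work of Koh, and the second on theorems of Nagata and Chevalley.
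\begin{enumerate}
\item For a finitely generated domain $R$ over a field, $I$ has superheight at most 1 if and only if every closed subvariety of $\Spec R\setminus V(I)$ of dimension at most 2 is affine.
\item If an open subset of an affine surface is not affine, then the preimage of its complement in the normalization of the surface has an isolated point.
\end{enumerate}

\begin{theorem}
It is undecidable whether an ideal in a finitely generated $K$-domain, both given by equations over $\QQ$, has superheight at most~1.
\end{theorem}

\begin{proof}
Embed $X_f$ in $\Gm^k\times\PP^N$, and let $R$ be its homogeneous coordinate ring over $K[t_1^{\pm1},\ldots,t_k^{\pm1}]$. Let $I$ be the part of positive degree of the homogeneous ideal of $X_f\setminus U_f$. Both are computable from $f$. The variety $W=\Spec R\setminus V(I)$ is a Zariski locally trivial $\Gm$-torsor over $U_f$. We show that $I$ has superheight at least 2 if and only if $U_f$ contains a complete curve.

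Suppose that $C\subset U_f$ is a complete curve. Its homogeneous coordinate ring $R'$ is a two-dimensional quotient domain of $R$. Since $C$ misses the boundary, $IR'$ defines the vertex of the cone $\Spec R'$. So $IR'$ has height~2.

Now suppose that $U_f$ has no complete curve, but the superheight is at least~2. By the first fact, $W$ has a non-affine closed subvariety of dimension at most~2. This is a surface, because quasi-affine curves are affine. Apply the second fact to its closure in $\Spec R$, and pass to a neighbourhood of the isolated point. We obtain a normal surface $T$, a point $P\in T$ and a morphism $\theta\colon T\to\Spec R$ with $\theta^{-1}(W)=T\setminus\{P\}$.

By Lemma~\ref{Lm:Hartogs}, the composite $T\setminus\{P\}\to W\to U_f$ extends over $P$. Trivialize the torsor $W$ near the image of $P$. The fibre coordinate of $\theta$ is then a unit on a punctured neighbourhood of $P$, and by normality it extends to a unit at $P$. So the restriction of $\theta$ to $T\setminus\{P\}$ extends to a morphism $T\to W$. This morphism must coincide with $\theta$, which contradicts $\theta(P)\notin W$.
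\end{proof}

\subsection*{Future Work}

Three natural questions are not answered by our method.
\begin{enumerate}
\item We do not determine whether nefness, strict nefness or affineness is decidable. Our divisor $D$ is nef for every $t$. It is never strictly nef, since it has degree zero on its own components. Affineness of a given variety can be certified by a finite computation, so it cannot be one of the classes in Theorem~\ref{Th:between}.
\item What is the least dimension in which the existence of a complete curve is undecidable? Each unknown costs two dimensions in our construction, so small dimensions would need a different encoding.
\item In characteristic $p$ the integers form a finite subset of the ground field, and the test of Subsection~\ref{Ss:int} loses its force. Is the problem decidable over $\overline{\mathbb F}_p$?
\end{enumerate}

\end{document}
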